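\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\pt{\partial}
\newcommand*\di{\mathop{}\!\mathrm{d}}
\def\proofof#1{\begin{proof}[Proof of #1]}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\ }
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Sharp non-uniqueness for unforced 1D Vlasov-Poisson]{Sharp non-uniqueness for the unforced\\ one-dimensional Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove non-uniqueness for the one-dimensional Vlasov-Poisson equation without a source, for every bounded integrable ion density, including zero. The two solutions are nonnegative and compactly supported, their common initial datum belongs to $L^q$ for every $q<2$, and their spatial densities are bounded in every $L^p$, $p<\infty$, uniformly in time. We determine the exact threshold on both scales. A datum in $L^1\cap L^2$ has exactly one weak solution, and a bound $\|\rho\|_{L^p}\lesssim\Theta(p)$ guarantees uniqueness if and only if $\int^\infty\Theta(p)^{-1/2}\di p=\infty$. The construction also gives non-uniqueness on the torus and, for compactly supported spherically symmetric data, on $\R^d$ for every $d\geq2$.
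\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
The Vlasov-Poisson equation describes electrons which repel each other through the field they generate, possibly in the presence of a given distribution of ions. For regular data the one-dimensional Cauchy problem has been understood since \cite{Ior}. We ask how singular a solution must be before it ceases to be determined by its initial datum.

Most uniqueness criteria are stated in terms of the spatial density $\rho$. Loeper \cite{Loe} treated bounded densities, and Miot \cite{Miot} used the second-order structure of the characteristics to allow $\|\rho\|_{L^p}\lesssim p$. Orlicz and Yudovich classes were then considered in \cite{HM,CISS}. In one dimension, Bostan \cite{Bos} proved uniqueness of mild solutions for bounded data with a decaying majorant in velocity, and Hauray \cite{Hau} showed that it suffices for one of the two solutions to have bounded density.

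In the opposite direction, Majda, Majda and Zheng \cite{MMZ} found non-unique one-dimensional solutions with concentrated charges. Iacobelli \cite{Iac} obtained the first one-dimensional examples with values in $L^1$, by adapting the self-similar instability method of Vishik \cite{Vis}. For each $p<\infty$, she constructs two solutions with densities bounded in $L^p$. They solve an equation with an additive source and with a specially chosen ion density, whose supremum is of order $t^{-2}$.

For the unforced equation, non-uniqueness was posed as an open problem in \cite[Section~7.3]{Ngu}, and it was recently proved in three dimensions by Huang, Wu and Xiong \cite{HWX}. For either sign of the interaction, they consider bounded data whose velocity moments satisfy $(\iint|v|^mf_0)^{1/m}\lesssim m^a$, and they prove that uniqueness holds if $a\leq1/3$ and can fail if $a>1/3$. Their examples have unbounded support, and they defer the planar problem to a separate paper. To our knowledge, no unforced $L^1$-valued example was known in dimension one or two.

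Unforced non-uniqueness has also been obtained for the two-dimensional Euler equations \cite{Choi,Coi,HQSZ1,HQSZ2}. In these works, as in \cite{HWX}, a discrepancy is passed from small to large scales through finitely many levels, and the number of levels is then sent to infinity. We follow this general scheme. The closest analogue of our dichotomy is \cite{HQSZ2}, where an integral condition on the growth of the $L^p$ norms of the vorticity is shown to be necessary and sufficient for uniqueness within a class of stationary vortex arrays.

\subsection{The main results}
We write $\rho_f=\int f\di v$ and consider
\be\label{eq:vp}
 \pt_tf+v\,\pt_xf+E\,\pt_vf=0,\qquad E=E[\rho_f-\rho_i],\qquad E[q]:=\tfrac12\sgn*\,q,
\ee
on $(0,T)\times\R^2$, with a prescribed ion density
\be\label{eq:ions}
 0\leq\rho_i\in L^\infty\bigl(0,T;L^1\cap L^\infty(\R)\bigr).
\ee
A \emph{weak solution} is a nonnegative distributional solution $f\in L^\infty(0,T;L^1(\R^2))$ such that $t\mapsto f(t)\in L^1(\R^2)$ is narrowly continuous on $[0,T]$. Throughout, $\Theta:[1,\infty)\to[1,\infty)$ is an arbitrary nondecreasing function, and
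\[
 I(\Theta):=\int_1^\infty\frac{\di p}{\sqrt{\Theta(p)}}.
\]

\begin{theorem}[Non-uniqueness without a source]\label{thm:main}
Let $\rho_i$ satisfy \eqref{eq:ions}, with $T^2\|\rho_i\|_{L^\infty}\leq1$. Let $\mathfrak m>0$, and assume $I(\Theta)<\infty$. Then there exist a datum $f_0\geq0$ of mass $\mathfrak m$ and two distinct weak solutions $f_+,f_-$ of \eqref{eq:vp} with $f_\pm(0)=f_0$, such that the following properties hold.
\begin{itemize}
\item[(i)] The solutions are compactly supported, $f_\pm(t)$ is equimeasurable with $f_0$ for every $t$, and $f_\pm\in C([0,T];L^q(\R^2))$ for every $q\in[1,2)$.
\item[(ii)] There is a constant $C$ such that
\be\label{eq:Theta}
 \sup_{t\in[0,T]}\|\rho_{f_\pm}(t)\|_{L^p}\leq C\,\Theta(p)\qquad\text{for every }p\in[1,\infty).
\ee
\item[(iii)] For every $\delta>0$, the densities $\rho_{f_\pm}$ are bounded on $[\delta,T]\times\R$. In particular, the fields are Lipschitz in $x$ for positive times.
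\end{itemize}
\end{theorem}

We may take $\rho_i=0$, in which case $T$ is arbitrary. We may also take any nonzero time-independent $\rho_i$ as in \eqref{eq:ions} and $\mathfrak m=\int\rho_i$, so that the plasma is neutral. The next result shows that the integrability in (i) and (ii) cannot be improved.

\begin{theorem}[Uniqueness]\label{thm:uniqueness}
Let $T>0$ and let $\rho_i$ satisfy \eqref{eq:ions}.
\begin{itemize}
\item[(i)] Every nonnegative $f_0\in L^1\cap L^2(\R^2)$ is the initial datum of exactly one weak solution of \eqref{eq:vp}.
\item[(ii)] A weak solution which satisfies \eqref{eq:Theta} with $I(\Theta)=\infty$ is the only weak solution with its initial datum.
\item[(iii)] The same is true of a weak solution with $\int_0^Tt\,\|\rho_f(t)\|_{L^\infty}\di t<\infty$.
\end{itemize}
\end{theorem}

Thus uniqueness holds for all data in $L^1\cap L^q$ if and only if $q\geq2$, and \eqref{eq:Theta} is a uniqueness criterion if and only if $I(\Theta)=\infty$. For instance, growth like $p^2(\log p)^2$ gives uniqueness, while growth like $p^2(\log p)^{2+\delta}$ does not for any $\delta>0$. The weight $t$ in (iii) is also optimal, by Remark~\ref{rem:endpoint}.

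Compared with the main theorem of \cite{Iac}, the source has been removed, the ion density is arbitrary and bounded, and one pair of solutions works for all finite $p$. Two features of that theorem cannot survive in this setting. The datum cannot vanish, because mass is conserved, and the fields cannot belong to $L^1(0,T;W^{1,\infty})$, by Theorem~\ref{thm:uniqueness}(iii).

The construction extends to the equation
\be\label{eq:vpd}
 \pt_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\nabla\Delta^{-1}(\rho_f-\rho_i).
\ee

\begin{theorem}[Other geometries]\label{thm:other}
Assume $I(\Theta)<\infty$. In each of the following settings there are $T>0$ and two distinct nonnegative compactly supported solutions of \eqref{eq:vpd} with the same initial datum, which satisfy \eqref{eq:Theta} and have bounded densities on $[\delta,T]$ for every $\delta>0$.
\begin{itemize}
\item[(i)] On $\T^d$, $d\geq1$, with $\rho_i=1$. Here $f_\pm\in C([0,T];L^q)$ for every $q\in[1,2)$.
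\item[(ii)] On $\R^d$, $d\geq2$, with $\rho_i=0$. Here $f_\pm$ are spherically symmetric, and $f_\pm\in C([0,T];L^q)$ for every $q\in[1,\frac{d+3}{d+1})$.
\end{itemize}
\end{theorem}

For $d=3$, part (ii) complements \cite{HWX}. Our data are unbounded, but they have compact support, which is impossible for bounded data by the uniqueness part of that work. We do not claim that the exponents in Theorem~\ref{thm:other} are optimal for $d\geq2$, and we do not treat the attractive interaction.

The proof does not use a spectral instability. The datum is a sum of \emph{levels}, indexed by $k\geq0$. Their masses decrease geometrically, and they act at times $t_k\downarrow0$. Each level contains a heavy beam, which collapses almost to a point at time $t_k$, and a light probe on its left. If the level is left alone, the probe overshoots the collapse point by a small distance $\eps$ and is ejected to the right with speed of order $\sqrt\eps\gg\eps$. This gain allows the ejected probe to cross the larger probe of level $k-1$ and to delay it by more than its own margin. Hence \emph{level $k-1$ ejects its probe exactly when level $k$ does not}. A chain of such inverters with no first element has two consistent states, which give $f_+$ and $f_-$. Chains of collisions with no first collision are a classical source of indeterminism for infinitely many point particles; see for example \cite{PL}.

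Two features of dimension one make the estimates sharp. First, a particle only feels the total mass on each side of it, so a level can wait for an arbitrarily long time without being disturbed. Second, the field of the electrons is monotone, so neighboring trajectories separate whenever mass passes between them. We use this to prevent the densities of the old levels from piling up.

\smallskip
The paper is organized as follows. Section~\ref{sec:model} introduces a particle system covering all the settings above. We construct the datum in Section~\ref{sec:datum}, prove that each level acts as an inverter in Section~\ref{sec:signal}, and estimate the density in Section~\ref{sec:density}. Theorems~\ref{thm:main} and~\ref{thm:other} are proved in Section~\ref{sec:proof}, and Theorem~\ref{thm:uniqueness} in Appendix~\ref{sec:uniqueness}.

\subsection{AI declaration}
This paper, including its proofs, was written by an AI system.

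\section{Lagrangian formulation}\label{sec:model}

\subsection{The particle system}
Let $G$ be bounded and measurable on $[0,T]\times\R$, and let $\alpha,h$ be functions on $\R$ with $\frac12\leq\alpha\leq2$ and $0\leq h\leq2$. We set
\[
 \Phi(t,x,Q,\lambda):=\alpha(x)\,Q+\lambda\,h(x)+G(t,x).
\]
We assume that $\Phi$ is $L$-Lipschitz in $x$ for all $Q,\lambda\in[0,1]$, and that $LT^2\leq1$. Each particle carries a constant parameter $\lambda\in[0,1]$ and moves according to
\be\label{eq:model}
 \ddot X=\Phi\bigl(t,X,Q(t,X),\lambda\bigr),\qquad
 Q(t,x):=Q_*+\text{mass in $(-\infty,x)$ at time $t$},
\ee
where the \emph{background} $Q_*\geq0$ is a constant. Equation \eqref{eq:vp} for a solution of mass $\mathfrak m$ is the case $Q_*=0$ and
\be\label{eq:1d}
 \alpha=1,\qquad h=0,\qquad G=-\tfrac12\mathfrak m-E[\rho_i],\qquad L=\|\rho_i\|_{L^\infty}.
\ee
The functions $\alpha$ and $h$ are only needed in spherical symmetry, where $\lambda$ is the squared angular momentum.

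A \emph{cloud} is a finite sum of measures $F(x,v,\lambda)\di x\di v\,\nu(\mathrm d\lambda)$, where $F\geq0$ is bounded with compact support and $\nu$ is a probability measure on $[0,1]$. Its \emph{particles} are the trajectories issuing from its support. Suppose that a cloud is prescribed at some time in $[0,T]$, and that $Q_*$ plus its mass is at most $1$. (The last restriction is unnecessary if $\alpha=1$.) Then \eqref{eq:model} has exactly one solution on $[0,T]$ with $Q$ Lipschitz in $x$.

We recall the classical argument. For any Lipschitz trial function $Q$ with values in $[0,1]$, the forces are bounded and the flow preserves $\mathrm dx\di v$ for each $\lambda$. The transported cloud therefore has spatial density bounded independently of the trial function. Two trial functions $Q_1,Q_2$ with this Lipschitz bound give flows, and hence cumulative masses, at distance at most $C\int\|Q_1-Q_2\|_{L^\infty}\di t$. So Picard iteration applies.

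\subsection{Comparison of trajectories}
We set $c(t):=\cos(\sqrt L\,t)$, so that $\frac12<c\leq1$ on $[0,T]$.

\begin{lemma}\label{lem:comparison}
The following properties hold.
\begin{itemize}
\item[(i)] Let $T'\leq T$, $\gamma\geq0$, and $\xi\in W^{2,\infty}(0,T')$. Suppose that $\xi(0)>\gamma T'^2$, $\dot\xi(0)\geq0$, and $\ddot\xi\geq-L|\xi|-\gamma$. Then $\xi>0$ on $[0,T']$.
\item[(ii)] Let $X_1,X_2$ solve the differential equation in \eqref{eq:model} with the same $\lambda$ and the same function $Q$, nondecreasing in $x$. Set
\[
 \xi:=X_1-X_2,\qquad\Xi:=\xi/c,\qquad w:=c\,\dot\xi-\dot c\,\xi.
\]
Then
\be\label{eq:lens}
 \dot\Xi=\frac w{c^2},\qquad\sgn(\Xi)\,\dot w\geq\frac14\,|Q(t,X_1)-Q(t,X_2)|.
\ee
\end{itemize}
\end{lemma}

\begin{proof}
In (i), as long as $\xi>0$ we have $\ddot\xi+L\xi\geq-\gamma$. Variation of constants then gives $\xi(t)\geq\xi(0)c(t)-\gamma t^2/2>0$. In (ii), differentiation gives the first identity and $\dot w=c\,(\ddot\xi+L\xi)$. If $\xi>0$, then $\ddot\xi\geq\alpha(X_1)\bigl(Q(t,X_1)-Q(t,X_2)\bigr)-L\xi$. The case $\xi<0$ is symmetric.
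\end{proof}

\section{Construction of the initial datum}\label{sec:datum}

\subsection{Choice of the scales}
We fix the absolute constants
\be\label{eq:constants}
 \beta:=10^7,\quad\omega:=10^{-4}\beta^{-2},\quad\eps:=\omega^2,\quad
 U:=\frac\omega{100},\quad g:=\frac{8U}\beta,\quad\mu:=16\beta\eps.
\ee
They satisfy $\eps\ll\mu\ll g\ll U\ll\omega$, and in particular
\be\label{eq:mu}
 6\mu\leq U/\beta=g/8.
\ee
We use two further parameters, $\eta>0$ and $0<\kappa\leq\eta^2$. The constants implicit in $O(\cdot)$ are absolute; they may depend on \eqref{eq:constants}, but not on $\eta$, $\kappa$ or the level. We fix $\eta$ so small that the finitely many terms $O(\eta)$ below are negligible compared with $\eps$, and that the terms $O(\kappa)$ are at most $\eta$. From now on we assume
\be\label{eq:alpha}
 |\alpha-1|\leq\kappa.
\ee

Let $(\tau_k)_{k\geq0}$ be a positive summable sequence, and set $\tau_k:=\tau_0$ for $k<0$. We define
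\[
 t_k:=\sum_{j\geq k}\tau_j,\qquad a_k:=t_k-3\tau_k,
\]
and we assume
\be\label{eq:tau}
 (1-\kappa)\tau_k\leq\tau_{k+1}\leq\tau_k,\qquad t_0\leq\min\{T,1\},\qquad Lt_0^2\leq\kappa.
\ee
Since $a_{k-1}-a_k=3\tau_k-2\tau_{k-1}$, we have
\be\label{eq:ak}
 \tfrac9{10}\tau_k\leq a_{k-1}-a_k\leq\tau_k.
\ee
In particular $a_k\downarrow0$ and $t_k<a_{k-4}$. Finally, we choose $M_0\in(0,\frac12]$ and set, for $k\geq0$,
\[
 M_k:=M_0\beta^{-k},\qquad N_k:=(1+\eta)\sum_{j\geq k}M_j,\qquad\lambda_k:=\kappa M_k\tau_k^2.
\]

\subsection{The walls and the levels}
Before it becomes active at time $a_k$, level $k$ will lie between two curves $\ell_{k+1}<\ell_k$. We call these curves \emph{walls}. They solve
\[
 \ddot\ell_k=\Phi(t,\ell_k,N_k,0).
\]
The \emph{variables of level $k$} are
\[
 s:=\frac{t-t_k}{\tau_k},\qquad y:=\frac{x-\ell_{k+1}(t)}{M_k\tau_k^2},\qquad z:=\frac{x-\ell_k(t)}{M_k\tau_k^2}.
\]
In these variables a prime denotes $\mathrm d/\mathrm ds$, and masses are measured in units of $M_k$. The times $a_k,t_{k+1},t_k$ correspond to $s=-3,-1,0$, and $a_{k-1}$ corresponds to a value in $[-2.1,-2]$. With $\theta:=\tau_{k+1}/\tau_k$, consecutive levels are related by
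\be\label{eq:convert}
 (y,y')\big|_{\text{level }k}=\beta^{-1}(\theta^2z,\theta z')\big|_{\text{level }k+1}.
\ee

We take $\ell_0(0)=\dot\ell_0(0)=0$. Given $\ell_k$, we choose the Cauchy data of $\ell_{k+1}$ at time $a_k$ so that $b(s):=y-z$ has the same value and derivative at $s=-3$ as
\[
 B(s):=g-\frac\eps2-Us+(1+\eta)\frac{s^2}2.
\]
By \eqref{eq:alpha} and \eqref{eq:tau}, $b''=1+\eta+O(\kappa(1+|b|))$. Hence
\be\label{eq:b}
 |b-B|+|b'-B'|+|b''-B''|=O(\kappa)\qquad\text{on }[-3,0].
\ee

\begin{defin}\label{def:level}
Let $J:=\eps/100$. Level $k$ is the cloud of mass $(1+\eta)M_k$ whose state at $s=-3$ consists of the following three groups.
\begin{itemize}
\item[(i)] The \emph{probe} $P_k$ has mass $\mu$ and labels $m\in[0,\mu]$. For these labels we set
\[
 Y_m(s):=g+m\,(s^2/2+J).
\]
\item[(ii)] The \emph{heavy beam} $H_k$ has mass $1-\mu$ and labels $m\in[\mu,1]$. For these labels we set
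\[
 Y_m(s):=g-\eps-Us+m\,(s^2/2+J).
\]
\item[(iii)] The \emph{sweeper} $W_k$ has mass $\eta$, and $(y,y')$ is uniformly distributed in $[\frac12,1]\times[-\frac52,-2]$.
\end{itemize}
In (i) and (ii), $(y,y')(-3)=(Y_m,Y_m')(-3)+\eta\zeta$, where $m$ is distributed according to Lebesgue measure and $\zeta$ is independent and uniform in $[-1,0]^2$. In all three groups, $\lambda$ is independent of the other variables and has a given law $\nu_k$ on $[0,\lambda_k]$.
\end{defin}

Level $k$ thus has the form $F_k\di x\di v\,\nu_k(\mathrm d\lambda)$, with
\be\label{eq:Fk}
 \|F_k\|_{L^\infty}\leq2\eta^{-2}M_k^{-1}\tau_k^{-3}.
\ee
At $s=-3$, all its particles satisfy $0<y\leq5$, $-4\leq y'\leq0$, and
\be\label{eq:start}
 |z|\leq5,\qquad0\leq z'\leq4,\qquad z+z'\leq-\eps/4.
\ee
Indeed, on $H_k$ we have
\[
 z=-\tfrac\eps2+mJ-\tfrac92(1+\eta-m)+\eta\zeta_1,\qquad z'=3(1+\eta-m)+\eta\zeta_2.
\]
On $P_k$ the pair $(z,z')$ is close to $(-\frac92,3)$. On $W_k$ we have $z\leq-3$ and $\frac12\leq z'\leq2$.

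The \emph{isolated motion} of level $k$ is the solution of \eqref{eq:model} on $[0,a_k]$ with background $N_{k+1}$ which has the above state at time $a_k$. We define the initial datum of level $k$ to be the value of this motion at $t=0$.

\begin{lemma}\label{lem:isolated}
In the isolated motion, the particles of level $k$ satisfy $\ell_{k+1}<X<\ell_k$ on $[0,a_k]$.
\end{lemma}

\begin{proof}
In this motion $N_{k+1}\leq Q\leq N_k$. We apply Lemma~\ref{lem:comparison}(i) backward in time from $a_k$. For $\xi=X-\ell_{k+1}$, we take $\gamma=0$ and use $y>0$, $y'\leq0$. For $\xi=\ell_k-X$, we take $\gamma=2\lambda_k$ and use \eqref{eq:start}, which gives $\dot\xi(a_k)\leq0$ and $\xi(a_k)\geq\frac\eps4M_k\tau_k^2>\gamma a_k^2$.
\end{proof}

\subsection{Separation of the levels}
For $K\geq0$, the \emph{$K$-th truncation} is the solution of \eqref{eq:model} on $[0,T]$ which starts from the initial data of the levels $0,\dots,K$ and has background $N_{K+1}$. The background stands in for the omitted levels. We fix $K$ until the end of Section~\ref{sec:density}; all the estimates are uniform in $K$.

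Subtracting the equation of $\ell_{k+1}$ from \eqref{eq:model}, we see that a particle of level at least $k$ satisfies
\be\label{eq:y0}
 y''=\frac{Q(t,X)-N_{k+1}}{M_k}+O\bigl(\kappa(1+|y|)\bigr)\qquad\text{whenever }Q(t,X)\leq2\beta^3M_k.
\ee
The error accounts for $\alpha-1$, for $\lambda h/M_k$, and for a Lipschitz term of size at most $L\tau_k^2|y|$.

\begin{prop}\label{prop:separation}
Let $0\leq k\leq K$. In the $K$-th truncation, the following properties hold.
\begin{itemize}
\item[(i)] On $[0,a_k]$, level $k$ follows its isolated motion.
\item[(ii)] On $[0,a_{k-1}]$, all particles of level at least $k$ lie to the left of $\ell_k$. At time $a_{k-1}$ they satisfy $|z|,|z'|\leq10$.
\item[(iii)] For $s\in[-3,0]$, all particles of level at least $k$ satisfy
\be\label{eq:y}
 y''=\frac{Q(t,X)-N_{k+1}}{M_k}+O(\kappa).
\ee
\item[(iv)] During $[a_k,a_{k-1}]$, each particle of $W_k$ passes from the right to the left of each particle of level greater than $k$. Their relative speed is at most $5M_k\tau_k$ on this interval.
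\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal S_k$ be the solution formed by the levels $k,\dots,K$ alone, with background $N_{K+1}$. We first prove (ii) for $\mathcal S_k$, by downward induction on $k$. For $k=K$ we regard $\mathcal S_{K+1}$ as empty.

By the induction hypothesis and Lemma~\ref{lem:isolated}, the wall $\ell_{k+1}$ separates $\mathcal S_{k+1}$ from the isolated motion of level $k$ on $[0,a_k]$. Their union therefore solves \eqref{eq:model}, and by uniqueness it coincides with $\mathcal S_k$ on this interval. In particular, all its particles lie to the left of $\ell_k$ there.

By \eqref{eq:convert}, at $s=-3$ the particles of level greater than $k$ satisfy
\be\label{eq:old}
 |y|,|y'|\leq10/\beta.
\ee
So \eqref{eq:start} holds for them as well. In $\mathcal S_k$ we have $0\leq Q\leq N_k$. Thus \eqref{eq:y0} and Gronwall's inequality give $y=O(1)$ on $[-3,-2]$, and
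\be\label{eq:acc}
 -3/\beta\leq y''\leq1.1,\qquad-2\leq z''\leq O(\kappa).
\ee
Together with \eqref{eq:start}, this gives $z\leq-\eps/4+O(\kappa)<0$ and $|z|,|z'|\leq10$ on $[-3,-2]$. The induction is complete.

On $[0,a_{k-1}]$, the walls separate $\mathcal S_k$ and the isolated motions of the levels $j<k$ from each other. Their union is therefore the $K$-th truncation, which proves (i) and (ii).

Since $t_k<a_{k-4}$, up to time $t_k$ the levels $j\leq k-4$ lie to the right of every particle of level at least $k$. For these particles $Q\leq2\beta^3M_k$, and (iii) follows from \eqref{eq:y0} and Gronwall's inequality.

Finally, by \eqref{eq:acc}, a particle of $W_k$ has $y\geq\frac12$ at $s=-3$ and $y\leq1-1.8+0.55\,(0.9)^2<-\frac13$ at $s=-2.1$. The particles of level greater than $k$ have $y<0$ at $s=-3$, and $y\geq-22/\beta$ at $s=-2.1$ by \eqref{eq:old} and \eqref{eq:acc}. The same bounds show that the relative velocities are at most $5$ in the variables of level $k$. This proves (iv).
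\end{proof}

\section{Transmission of the signal}\label{sec:signal}

We first show that the internal order of a probe or of a heavy beam is essentially preserved until the collapse, whatever the other particles do. The reason is that any other mass lying between two particles only pushes them further apart.

\begin{lemma}\label{lem:order}
Let $A$ be $P_k$ or $H_k$, and let $m_-$ be its smallest label. For $s\in[-3,0]$, the mass of $A$ to the left of a particle of $A$ with label $m$ is $m-m_-+O(\eta)$.
\end{lemma}

\begin{proof}
Set $R:=(8/J)^{1/2}$ and $\sigma(s):=10\eta J^{-1}e^{R(s+3)}$, so that $\sigma=O(\eta)$ on $[-3,0]$. It suffices to prove that two particles of $A$ with $m_1-m_2\geq\sigma(s)$ satisfy $y_1(s)>y_2(s)$.

If this fails, by compactness there is a first time $\bar s$ of failure, and we consider a pair for which it fails. For $s<\bar s$, we have $y_1(s)>y_2(s)$, and the mass between the two particles is at least $m_1-m_2-2\sigma(s)$. By \eqref{eq:y},
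\[
 (y_1-y_2)''\geq(Y_{m_1}-Y_{m_2})''-2\sigma(s)-O(\kappa).
\]
At $s=-3$, the value and the derivative of $y_1-y_2$ differ by at most $\eta$ from those of $Y_{m_1}-Y_{m_2}$. Integrating twice, we obtain
\[
 (y_1-y_2)(\bar s)\geq(m_1-m_2)J-\frac{2\sigma(\bar s)}{R^2}-4\eta-O(\kappa)\geq\frac34J\sigma(\bar s)-5\eta>0,
\]
which is a contradiction.
\end{proof}

\begin{defin}
A particle is \emph{$k$-slow} if, at time $t_k$ and in the variables of level $k$,
\[
 z\leq0,\qquad z'\leq2U.
\]
It is \emph{$k$-fast} if instead
\[
 0<z\leq U,\qquad\tfrac34\omega\leq z'\leq2000\,\omega.
\]
\end{defin}

\begin{prop}\label{prop:switch}
Let $0\leq k\leq K$. In the $K$-th truncation, all particles of $H_j$, $j\geq k$, are $k$-slow. All particles of $P_k$ are $k$-fast if $K-k$ is even, and $k$-slow if $K-k$ is odd.
\end{prop}

\begin{proof}
\step{1}{The continuity argument.}
For $t\in[a_k,t_k]$ we consider the following condition, written in the variables of level $k$:
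\begin{equation}\tag{$\mathrm F_k$}
 \begin{cases}
 y>g/2&\text{on }P_k\cup H_k,\\
 y<g/2&\text{on }H_j\text{ for all }j>k,\text{ and also on }P_{k+1}\text{ if }t\leq t_{k+1}.
 \end{cases}
\end{equation}
It holds at $t=a_k$, by Definition~\ref{def:level} and Proposition~\ref{prop:separation}. Let $t^*$ be the first time at which one of the conditions $(\mathrm F_0),\dots,(\mathrm F_K)$ fails. If none fails, we set $t^*:=t_0$. We prove the following statements by downward induction on $k$.
\begin{itemize}
\item[(a)] For $t\in[a_k,t_k]$ with $t\leq t^*$, condition $(\mathrm F_k)$ holds, and $z\leq U$ on $P_k$ and on all $H_j$, $j\geq k$.
\item[(b)] If $t_k\leq t^*$, the conclusion of the proposition holds for $k$.
\end{itemize}
By (a), no condition fails at $t^*$. So $t^*=t_0$, and (b) proves the proposition.

We fix $k$, work in the variables of level $k$, and only consider times $t\in[a_k,t_k]$ with $t\leq t^*$. We claim that, for $t<t^*$ and $i<k$,
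\be\label{eq:right}
 P_i\cup H_i\text{ lies to the right of }P_k\cup H_k.
\ee
If $t\leq a_i$, this follows from Proposition~\ref{prop:separation}. If $t>a_i$ and $i=k-1$, it follows from $(\mathrm F_{k-1})$. If $t>a_i$ and $i<k-1$, then $P_k\cup H_k$ is to the left of $H_{k-1}$ by $(\mathrm F_{k-1})$, and $H_{k-1}$ is to the left of $P_i\cup H_i$ by $(\mathrm F_i)$.

The sweepers of level at most $k-4$ lie to the right of all particles of level at least $k$. The other sweepers have total mass $O(\eta)$. So the sweepers only contribute $O(\eta)$ to \eqref{eq:y}.

\step{2}{The slow particles of the earlier levels.}
For $s\leq-1$, statement (a) for $k+1$ and \eqref{eq:convert} give $y\leq U/\beta<g/2$ on $P_{k+1}$ and on all $H_j$, $j>k$.

For $s\geq-1$, consider a $(k+1)$-slow particle of level greater than $k$. It has $y(-1)\leq0$ and $y'(-1)\leq2U/\beta$. As long as $y<g/2$, it lies to the left of $P_k\cup H_k$, so \eqref{eq:y} and \eqref{eq:right} give $y''\leq O(\eta)$. Since $3U/\beta<g/2$, we conclude that
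\be\label{eq:slow}
 y\leq\frac{3U}\beta(s+1)<\frac g2,\qquad y'\leq\frac{3U}\beta\qquad\text{for }s\geq-1.
\ee
By (b) for $k+1$, this applies to all $H_j$, $j>k$. By \eqref{eq:b}, we have $b\geq g-\eps$ and $b'(0)=-U+O(\kappa)$. Hence these particles satisfy $z<0$ throughout, and $z'(0)\leq2U$. This proves (a) and (b) for them.

\step{3}{The motion of level $k$.}
Consider a particle of $P_k\cup H_k$ with label $m$. If it belongs to $P_k$, let $n(s)\in[0,1]$ be the mass of $H_k$ to its left. If it belongs to $H_k$, let $-n(s)\in[0,\mu]$ be the mass of $P_k$ to its right. In both cases, let $r(s)$ be the mass of $P_{k+1}$ to its right. Then $0\leq r\leq\mu/\beta=16\eps$, and $r=0$ for $s\leq-1$.

The beams $H_j$, $j>k$, are to the left of the particle. The probes $P_j$, $j\geq k+2$, have total mass at most $2\mu/\beta^2=32\eps/\beta$. Hence \eqref{eq:y}, \eqref{eq:right} and Lemma~\ref{lem:order} give $|y''-(m+n-r)|\leq\eps/1000$. Since $Y_m''=m$, we obtain
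\be\label{eq:Duhamel}
 \begin{aligned}
 \Bigl|y(s)-Y_m(s)-\int_{-3}^s(s-u)(n-r)(u)\di u\Bigr|&\leq\frac\eps{100},\\
 \Bigl|y'(s)-Y_m'(s)-\int_{-3}^s(n-r)(u)\di u\Bigr|&\leq\frac\eps{100}.
 \end{aligned}
\ee
In the first line, the contribution of $r$ has size at most $8\eps$. In particular,
\be\label{eq:lower}
 y\geq g-9\eps\ \text{ on }P_k,\qquad y\geq g+U|s|-6\mu\ \text{ on }H_k.
\ee
By \eqref{eq:mu} and Step~2, this proves $(\mathrm F_k)$.

On $H_k$ we have $n-r\leq0$, and therefore
\be\label{eq:upperH}
 y\leq g-\eps+U|s|+\frac{s^2}2+\frac\eps{50},\qquad y'(0)\leq-U+\frac\eps{100}.
\ee
Comparing with \eqref{eq:b}, we see that $z<0$ on $H_k$ and that these particles are $k$-slow.

Until $P_k$ and $H_k$ first touch, $n=0$ for all their particles. During this time, \eqref{eq:Duhamel} shows that the distance from $P_k$ to $H_k$ is at least $U|s|-10\eps$. So they do not touch for $s<-10\eps/U=-1000\,\omega$. Using \eqref{eq:Duhamel} again, we obtain on $P_k$
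\be\label{eq:upperP}
 y\leq g+6\mu,\qquad z\leq6\mu+\eps\leq U,\qquad z'(0)\leq2000\,\omega.
\ee
This completes the proof of (a). It remains to prove (b) for $P_k$, so we now assume $t_k\leq t^*$.

\step{4}{If $k=K$ or $P_{k+1}$ is $(k+1)$-slow, then $P_k$ is $k$-fast.}
In this case $r\equiv0$, by \eqref{eq:slow}. So \eqref{eq:Duhamel} gives $y\geq g-\eps/100$ on $P_k$. For $|s|\leq\omega$, estimate \eqref{eq:upperH} gives $y\leq g-\eps/2+3\eps/100$ on $H_k$. Thus during $[-\omega,0]$ the whole probe is to the right of the whole beam, and $n=1-\mu$ on $P_k$. It follows that
\[
 z'(0)\geq(1-\mu)\omega-\frac\eps{100}\geq\frac34\omega,\qquad z(0)\geq\frac\eps2-\frac\eps{100}-O(\kappa)>0.
\]
The upper bounds in the definition of a $k$-fast particle are given by \eqref{eq:upperP}.

\step{5}{If $P_{k+1}$ is $(k+1)$-fast, then $P_k$ is $k$-slow.}
By \eqref{eq:convert}, a particle of $P_{k+1}$ satisfies
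\[
 0<y(-1)\leq\frac U\beta,\qquad\frac{2\omega}{3\beta}\leq y'(-1)\leq\frac{2000\,\omega}\beta.
\]
As long as it is to the right of all $H_j$, $j>k$, equation \eqref{eq:y} gives $y''\geq-2\mu/\beta-O(\eta)\geq-\mu$. Hence
\[
 y(s)\geq y(-1)+\frac\omega{2\beta}(s+1).
\]
By \eqref{eq:slow}, it does stay to the right of these beams, so this bound holds on $[-1,0]$. For $s\geq-\frac34$ we get $y>\omega/(8\beta)>g+6\mu$. By \eqref{eq:upperP}, the whole of $P_{k+1}$ has then crossed $P_k$.

On the other hand, as long as the particle is to the left of $H_k$, we have $y''\leq\mu+O(\eta)$, and hence $y\leq3000\,\omega/\beta<U/4$. By \eqref{eq:lower}, it cannot reach $H_k$ while $s\leq-\frac14$. We have shown that
\[
 r=16\eps\ \text{ on }P_k\text{ for }s\geq-\tfrac34,\qquad r=0\ \text{ on }H_k\text{ for }s\leq-\tfrac14.
\]
We already know that $P_k$ and $H_k$ do not touch for $s\leq-\frac14$. For $s\in[-\frac14,0]$ and up to a first contact, \eqref{eq:Duhamel} bounds their distance from below by
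\[
 -\eps+8\eps\Bigl[\bigl(s+\tfrac34\bigr)^2-\bigl(s+\tfrac14\bigr)^2\Bigr]-\frac\eps{50}\geq\eps-\frac\eps{50}>0.
\]
So there is no contact on $[-3,0]$, and $n\equiv0$. At $s=0$ the probe is to the left of $H_k$, which gives $z<0$. Finally, \eqref{eq:Duhamel} gives $y'(0)\leq\eps/100$, so $z'(0)\leq2U$.
\end{proof}

\section{Bounds on the spatial density}\label{sec:density}

After a level has acted, it may overlap with many others. The sweepers ensure that its density then decays geometrically with the number of levels that have acted since. We denote by $\rho_j$ the spatial density of level $j$, and we set $\rho:=\sum_j\rho_j$.

\begin{prop}\label{prop:density}
There is a constant $C$, depending only on $\eta$, such that in every truncation
\be\label{eq:Linfty}
 \|\rho(t)\|_{L^\infty}\leq C\tau_k^{-2}\qquad\text{for }k\geq0\text{ and }t\in[a_k,T],
\ee
and
\be\label{eq:Lp}
 \|\rho(t)\|_{L^p}^p\leq\sum_{j\geq0}(C\tau_j^{-2})^p\,\beta^{-j}\qquad\text{for }p\in[1,\infty)\text{ and }t\in[0,T].
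\ee
\end{prop}

\begin{proof}
\step{1}{One level.}
Consider two particles of level $j$ with the same $\lambda$, which have the same position at time $t$ and satisfy $\dot X_1(t)-\dot X_2(t)=\Delta>0$. In the notation of Lemma~\ref{lem:comparison}(ii), we have $\Xi(t)=0$ and $w(t)\geq\Delta/2$. By \eqref{eq:lens}, $w$ is positive on $[0,T]$, and both $w$ and $|\Xi|$ increase as time moves away from $t$ in either direction.

At time $a_j$ we have $|\xi|\leq5M_j\tau_j^2$, $|\dot\xi|\leq4M_j\tau_j$, and $|\dot c|\tau_j\leq Lt_0^2\leq\kappa$. Hence
\be\label{eq:waj}
 \Delta/2\leq w(t)\leq w(a_j)\leq5M_j\tau_j.
\ee
For fixed $(t,x,\lambda)$, the velocity support of level $j$ therefore has diameter at most $10M_j\tau_j$. The flow preserves the bound \eqref{eq:Fk}. Integrating in $v$ and $\lambda$, we obtain
\be\label{eq:one}
 \|\rho_j(t)\|_{L^\infty}\leq C\tau_j^{-2}\qquad\text{for every }t\in[0,T].
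\ee

\step{2}{The effect of the sweepers.}
Suppose in addition that $t\geq a_k$, and let $k+2\leq i<j$. By Proposition~\ref{prop:separation}(iv), during $[a_i,a_{i-1}]$ every particle of $W_i$ passes from the right of both particles to the left of both. On this interval $|\xi|\geq\frac12|\Xi(a_{i-1})|$. So each particle of $W_i$ spends a time at least $|\Xi(a_{i-1})|/(10M_i\tau_i)$ between them. Since $W_i$ has mass $\eta M_i$, inequality \eqref{eq:lens} gives
\[
 w(a_i)-w(a_{i-1})\geq\frac{\eta}{40\tau_i}\,|\Xi(a_{i-1})|.
\]
Also, since $a_{i-2}\leq t$, the identity in \eqref{eq:lens} and \eqref{eq:ak} give
\[
 |\Xi(a_{i-1})|\geq(a_{i-2}-a_{i-1})\,w(a_{i-2})\geq\tfrac9{10}\tau_i\,w(a_{i-2}).
\]
Therefore $w(a_i)\geq(1+\eta/50)\,w(a_{i-2})$. By iteration,
\[
 w(a_j)\geq(1+\eta/50)^{(j-k-2)/2}\,w(t).
\]
We use this in \eqref{eq:waj}, together with $\tau_j\geq(1-\kappa)^{j-k}\tau_k$. For $j\geq k$, we find
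\[
 \|\rho_j(t)\|_{L^\infty}\leq C\bigl[(1+\eta/50)^{-1/2}(1-\kappa)^{-2}\bigr]^{j-k}\tau_k^{-2}.
\]
Since $\kappa\leq\eta^2$ and $\eta$ is small, the bracket is at most $1-\eta/200$. Summing over $j$, we get
\be\label{eq:tail}
 \Bigl\|\sum_{j\geq k}\rho_j(t)\Bigr\|_{L^\infty}\leq C\tau_k^{-2}\qquad\text{for }t\geq a_k.
\ee

\step{3}{Conclusion.}
For $t>0$, let $k\geq0$ be the smallest index with $a_k\leq t$. By Proposition~\ref{prop:separation}, the functions $\rho_0(t),\dots,\rho_{k-1}(t)$ and $\sum_{j\geq k}\rho_j(t)$ have disjoint supports. They are bounded by \eqref{eq:one} and \eqref{eq:tail}, and their masses are at most $1,\beta^{-1},\dots,\beta^{-k}$ respectively, up to a factor $2$. Since $\tau_j\leq1$ is nonincreasing, both estimates follow. At $t=0$ all the levels are disjoint, and \eqref{eq:one} suffices.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:other}}\label{sec:proof}

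We first choose time scales adapted to $\Theta$.

\begin{lemma}\label{lem:times}
If $I(\Theta)<\infty$, there is a sequence $(\tau_k)$ which satisfies \eqref{eq:tau} and such that, for some $C$,
\[
 \tau_k^{-1}\leq C(1+k)^2,\qquad\sum_{j\geq0}\tau_j^{-2p}\beta^{-j}\leq\bigl(C\,\Theta(p)\bigr)^p\qquad\text{for all }k\geq0,\ p\geq1.
\]
\end{lemma}

\begin{proof}
For $n\geq1$ we set
\[
 \sigma_n:=n^{-2}\sum_{i=1}^ni\,\Theta(i)^{-1/2}.
\]
Then $\sum_n\sigma_n\leq2\sum_i\Theta(i)^{-1/2}<\infty$ and $\sigma_n\geq\frac12\Theta(n)^{-1/2}$. The sequence $n^2\sigma_n$ is increasing. The sequence $\sigma_n$ is nonincreasing, because it is the product of $\frac{n+1}{2n}$ and a weighted running average of a nonincreasing sequence. In particular $\sigma_{n+1}/\sigma_n\to1$. So $\tau_k:=\sigma_{k+n_0}$ satisfies \eqref{eq:tau} if $n_0$ is large, and it satisfies the first estimate.

Given $p$, let $n:=\lfloor p\rfloor\geq p/2$. The two monotonicity properties give
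\[
 \tau_j^{-2}\leq\sigma_n^{-2}\Bigl(1+\frac{j+n_0}n\Bigr)^4\leq4\,\Theta(p)\,e^{8(j+n_0)/p}.
\]
The second estimate follows because $e^8<\beta/2$.
\end{proof}

We can now pass to the limit in the truncations. The first two steps below apply to the general system \eqref{eq:model}, and we shall use them again.

\proofof{Theorem~\ref{thm:main}}
\step{1}{Two limits.}
We take $(\tau_k)$ from Lemma~\ref{lem:times}. The forces are bounded by $O(M_0)+\|G\|_{L^\infty}$. By Proposition~\ref{prop:separation}(ii) with $k=0$, all particles of all truncations therefore satisfy
\be\label{eq:support}
 |X(t)|+T|\dot X(t)|\leq O\bigl((M_0+\|G\|_{L^\infty})\,T^2\bigr)\qquad\text{on }[0,T].
\ee
Let $Q^K$ be the function $Q$ of the $K$-th truncation. By \eqref{eq:Linfty} and \eqref{eq:support}, it is Lipschitz in $(t,x)$ on $[\delta,T]\times\R$, uniformly in $K$, for every $\delta>0$. We extract a subsequence of even $K$ along which $Q^K\to Q^+$, and a subsequence of odd $K$ along which $Q^K\to Q^-$, uniformly on each of these sets.

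Fix $k$. On $[0,a_k]$, the trajectories of level $k$ do not depend on $K\geq k$. On $[a_k,T]$, they converge uniformly to trajectories of the Lipschitz field associated with $Q^\pm$. In the limit, level $k$ is thus transported by trajectories of \eqref{eq:model} with $Q=Q^\pm$, through maps which preserve $\mathrm dx\di v$. We call its density $F_k^\pm$.

The levels beyond $k$ and the background have total mass $N_{k+1}$, which tends to zero. So $Q^\pm$ is the cumulative mass of all the limiting levels, with $Q_*=0$. We have obtained two solutions of \eqref{eq:model} with the same initial datum. The bounds \eqref{eq:Linfty} and \eqref{eq:Lp} pass to the limit, and by Lemma~\ref{lem:times} the latter gives \eqref{eq:Theta}.

\step{2}{The limits are distinct.}
In the variables of level $0$, choose a continuous function $\psi(z,z')$ with values in $[0,1]$, equal to $1$ for $z'\geq\frac34\omega$ and to $0$ for $z'\leq2U$. We integrate it against the $K$-th truncation at time $t_0$ and apply Proposition~\ref{prop:switch} with $k=0$.

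If $K$ is even, the probe $P_0$ is fast, so the integral is at least $\mu M_0$. If $K$ is odd, only the sweepers and the probes $P_j$, $j\geq1$, can contribute, so the integral is at most $(2\eta+2\mu/\beta)M_0\leq\mu M_0/2$. These inequalities pass to the limit.

\step{3}{The one-dimensional equation.}
We now take \eqref{eq:1d}, with $\nu_k=\delta_0$ and with $M_0$ so small that $N_0<\mathfrak m$. Let $F_\infty$ be the solution of \eqref{eq:model} with background $N_0$ which starts from a cloud of mass $\mathfrak m-N_0$ with $\lambda=0$. We place this cloud so far to the right that it never meets the region \eqref{eq:support}, and we set
\[
 f_\pm:=F_\infty+\sum_{k\geq0}F_k^\pm.
\]
Each term is continuous in time with values in $L^q$, $q<\infty$. By \eqref{eq:Fk},
\[
 \|F_k^\pm(t)\|_{L^q}^q\leq C_q\,M_k^{2-q}\,\tau_k^{-3(q-1)}.
\]
Since $\tau_k^{-1}$ grows at most polynomially, the series converges in $C([0,T];L^q)$ for every $q<2$. Each term solves the linear Vlasov equation with the field $E[\rho_{f_\pm}-\rho_i]$. Hence $f_\pm$ are weak solutions of \eqref{eq:vp}, and they are distinct by Step~2.

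Two levels $j>k$ are separated by a wall on $[0,a_j]$, and are afterwards carried by the same Lipschitz flow. So their supports in phase space remain disjoint, and $f_\pm(t)$ is equimeasurable with $f_0$. Properties (ii) and (iii) follow from Step~1, since $F_\infty$ has bounded density.
\end{proof}

\begin{remark}\label{rem:endpoint}
We may instead take $\tau_k=\tau_0(1-\kappa)^k$, with $\tau_0$ small. Then $t_k=\tau_k/\kappa$, and \eqref{eq:Linfty} gives
\[
 \|\rho_{f_\pm}(t)\|_{L^\infty}\leq Ct^{-2}.
\]
Given $p<\infty$ and $q<2$, the series in \eqref{eq:Lp} and in Step~3 converge if $\kappa$ is small enough. So these two solutions belong to $C([0,T];L^q)$ and have densities bounded in $L^p$. In particular, the weight $t$ in Theorem~\ref{thm:uniqueness}(iii) cannot be replaced by $t^{1+\delta}$ for any $\delta>0$. This is the rate found in \cite{Iac}, now with no source and with a fixed ion density.
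\end{remark}

\proofof{Theorem~\ref{thm:other}}
To prove (i), we start with $d=1$. Suppose that $\rho$ has mass $1$, has center of mass $\bar x$, and is supported in an interval of length less than $1$. On this interval, the periodic field is $Q-\frac12-(x-\bar x)$. We therefore take $\alpha=1$, $h=0$, and $G=-\frac12-(x-\frac14)$ for $|x|\leq1$, extended by constants.

We repeat the preceding proof with $\mathfrak m=1$ and with $T$ and $M_0$ small. This time we place the cloud $F_\infty(0)$ in a small neighborhood of $(\frac14,0)$, in such a way that the whole datum has center of mass $\frac14$ and zero momentum. This is possible by \eqref{eq:support}. For small $T$, the cloud $F_\infty$ does not meet the levels, and all the particles stay in $[-\frac18,\frac38]$. Since $\int(Q-\frac12)\rho\di x=0$, the center of mass solves $\ddot{\bar x}=-(\bar x-\frac14)$, so $\bar x\equiv\frac14$. The periodic extensions of $f_\pm$ therefore solve \eqref{eq:vpd} on $\T$. For $d\geq2$, we multiply them by a smooth compactly supported probability density in $(v_2,\dots,v_d)$.

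To prove (ii), we use the coordinates $r=|x|$, $u=x\cdot v/|x|$ and $\lambda=|x|^2|v|^2-(x\cdot v)^2$. For a radial density, let $Q$ be the mass in the ball of radius $r$ divided by $|\mathbb S^{d-1}|$. Then $E=Q\,x/|x|^d$. Along the characteristics, $\lambda$ is constant and
\[
 \ddot r=Q\,r^{1-d}+\lambda\,r^{-3}.
\]
This is \eqref{eq:model} for $X=r-1$, with $G=0$, $\alpha(X)=(1+X)^{1-d}$ and $h(X)=(1+X)^{-3}$. We choose $\delta_0>0$ such that \eqref{eq:alpha} and $h\leq2$ hold for $|X|\leq\delta_0$, and we extend $\alpha$ and $h$ by constants outside this interval. We then choose $T\leq1$ with $LT^2\leq1$, and $M_0$ so small that \eqref{eq:support} keeps all the particles in $|X|<\delta_0$.

The image of Lebesgue measure under $(x,v)\mapsto(r,u,\lambda)$ is a constant multiple of $\mathrm dr\di u\,\lambda^{(d-3)/2}\di\lambda$. We take $\nu_k$ proportional to $\lambda^{(d-3)/2}\di\lambda$ on $[0,\lambda_k]$, and apply Steps~1 and~2 above. We then set
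\[
 f_k^\pm(t,x,v):=c_d\,\lambda_k^{-(d-1)/2}\,F_k^\pm(t,r-1,u,\lambda)\,\mathbf 1_{\{\lambda\leq\lambda_k\}},\qquad f_\pm:=\sum_{k\geq0}f_k^\pm.
\]
The constant $c_d$ is chosen so that the image of $f_k^\pm\di x\di v$ is $|\mathbb S^{d-1}|$ times level $k$. The field of $f_\pm$ is then $Q^\pm x/|x|^d$, and each $f_k^\pm$ is transported by its characteristics. The spatial density of $f_\pm$ is $r^{1-d}$ times the one-dimensional density, so it satisfies the same bounds. Finally, \eqref{eq:Fk} and the definition of $\lambda_k$ give
\[
 \|f_k^\pm(t)\|_{L^q}^q\leq C_q\,M_k^{1-(q-1)(d+1)/2}\,\tau_k^{-(d+2)(q-1)}.
\]
Hence the series converges in $C([0,T];L^q)$ for $q<\frac{d+3}{d+1}$. Its sums $f_\pm$ solve \eqref{eq:vpd}, and they are distinct by Step~2.
\end{proof}

\appendix
\section{The uniqueness criteria}\label{sec:uniqueness}

We compare two solutions along their trajectories. As in \cite{Hau}, only one of the two densities enters the estimate. The second-order Osgood argument for (ii) goes back to \cite{Miot,HM,CISS}, and the division by $t$ for (iii) is taken from \cite{Iac}. The additional ingredient for (i) is Lemma~\ref{lem:tube}, which bounds the density on average along a trajectory.

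\subsection{Preliminary estimates}
We use the superposition principle \cite[Theorem~3.4]{AC}, in the following form. Let $(\mu_t)_{t\in[0,T]}$ be a narrowly continuous curve of finite nonnegative measures on $\R^n$ which solves $\pt_t\mu+\operatorname{div}(\mathbf b\mu)=0$, with $\int_0^T\!\int|\mathbf b|/(1+|Z|)\di\mu_t(Z)\di t<\infty$. Then $\mu_t$ is the marginal at time $t$ of a measure concentrated on integral curves of $\mathbf b$.

This applies to every weak solution, because $E$ is bounded. In particular the mass is conserved, and $E=Q+G$ with the notation of \eqref{eq:model} and \eqref{eq:1d}. In this appendix we do not assume $LT^2\leq1$.

For $\delta>0$, let $\chi_\delta$ be a smooth probability density supported in $[-\delta,\delta]$. We consider the regularized equation in which $Q$ is replaced by $Q*\chi_\delta$. Its interaction kernel is bounded and Lipschitz. By the usual fixed-point argument \cite{Dob}, for every nonnegative $f_0\in L^1$ it has a unique solution, transported by a measure-preserving flow. We call this the \emph{$\delta$-solution}, and by a $0$-solution we mean any weak solution of \eqref{eq:vp}.

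Let $f_1$ be a $\delta_1$-solution and $f_2$ a $\delta_2$-solution with the same datum. We disintegrate their measures on curves with respect to the initial point, and we take the product of the conditional measures. This gives a measure $\pi$ on pairs $(X_1,X_2)$ of trajectories with the same initial position and velocity. We set
\[
 D(t):=\operatorname*{ess\,sup}_{\pi}\,\max_{s\leq t}|X_1(s)-X_2(s)|.
\]
This function is nondecreasing and Lipschitz, and $D(t)\leq Ct^2$, because the fields are bounded.

\begin{lemma}\label{lem:force}
For $\pi$-almost every pair and almost every $t$,
\be\label{eq:force}
 |\ddot X_1-\ddot X_2|\leq LD(t)+\int_{|x-X_1(t)|\leq2D(t)+\delta_1+\delta_2}\rho_{f_1}(t,x)\di x.
\ee
\end{lemma}

\begin{proof}
The first term bounds the contribution of $G$. The self-consistent part of $\ddot X_j$ is $\int\Psi_j(X_j-\widetilde X_j)\di\pi(\widetilde X_1,\widetilde X_2)$. Here $\Psi_j$ takes values in $[0,1]$, equals $1$ on $(\delta_j,\infty)$, and vanishes on $(-\infty,-\delta_j)$. If $|X_1-\widetilde X_1|>2D+\delta_1+\delta_2$, then $X_2-\widetilde X_2$ has the same sign as $X_1-\widetilde X_1$ and modulus greater than $\delta_2$, so the two integrands agree. Otherwise they differ by at most $1$.
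\end{proof}

\begin{lemma}\label{lem:tube}
Let $f$ be the $\delta$-solution with datum $f_0\in L^1\cap L^2$, where $\delta>0$. For every characteristic $\overline X$ and every $r\in(0,\frac12]$,
\[
 \int_0^T\int_{|x-\overline X(t)|\leq r}\rho_f(t,x)\di x\di t\leq C\,r\sqrt{\log(1/r)},
\]
where $C$ depends only on $T$, $L$, $\|f_0\|_{L^1}$ and $\|f_0\|_{L^2}$.
\end{lemma}

\begin{proof}
The $L^1$ and $L^2$ norms are conserved, so by subdividing the time interval we may assume $LT^2\leq1$. For $Z\in\R^2$, let $\Xi(t,Z)$ and $w(t,Z)$ be the quantities of Lemma~\ref{lem:comparison}(ii) for the characteristic issuing from $Z$ and for $\overline X$. For each $t$, the map $Z\mapsto(\Xi,w)$ preserves area.

By \eqref{eq:lens}, the product $\Xi w$ is nondecreasing in time. So $|\Xi|$ is first nonincreasing and then nondecreasing. Since $|w|\leq|\dot\Xi|$, we deduce
\be\label{eq:flux}
 \int_0^T\mathbf 1_{\{|\Xi|\leq2r\}}\,|w|\di t\leq4r\qquad\text{for every }Z.
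\ee

The integral in the statement is at most the integral of $f_0(Z)$ over the set of $(t,Z)$ where $|\Xi|\leq2r$. We split this set according to the size of $w$. By \eqref{eq:flux}, the part where $|w|\geq1$ contributes at most $4r\|f_0\|_{L^1}$. The part where $|w|\leq r$ has sections of area $8r^2$, so it contributes at most $3Tr\|f_0\|_{L^2}$. On the remaining part $\Omega$, the Cauchy-Schwarz inequality and \eqref{eq:flux} give
\[
 \iint_\Omega f_0\leq\Bigl(\iint_\Omega f_0^2\,|w|\Bigr)^{1/2}\Bigl(\iint_\Omega\frac1{|w|}\Bigr)^{1/2}\leq\bigl(4r\|f_0\|_{L^2}^2\bigr)^{1/2}\Bigl(8Tr\log\frac1r\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Proof of the uniqueness theorem}

\proofof{Theorem~\ref{thm:uniqueness}}
\step{1}{Proof of (i).}
Let $f_1$ be the $\delta$-solution, with $\delta>0$ small, and let $f_2$ be a $\delta_2$-solution with $0\leq\delta_2\leq\delta$. Set $r(t):=2D(t)+2\delta$, which is nondecreasing. We integrate \eqref{eq:force} over $[0,t]$ and apply Lemma~\ref{lem:tube} with radius $r(t)$. As long as $r(t)\leq\frac12$, we obtain
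\[
 |\dot X_1(t)-\dot X_2(t)|\leq C\,r(t)\sqrt{\log(1/r(t))}.
\]
Hence $\dot r\leq Cr\sqrt{\log(1/r)}$, with $r(0)=2\delta$. Integrating, we find
\[
 \sqrt{\log(1/r(t))}\geq\sqrt{\log(1/(2\delta))}-Ct.
\]
So the distances between the coupled positions and velocities tend to zero as $\delta\to0$, uniformly in time and in $\delta_2$.

Taking $\delta_2=0$, we see that every weak solution is the narrow limit of the $\delta$-solutions. This proves uniqueness. Taking $\delta_2>0$, we see that the regularized flows converge uniformly on the support of $f_0$. The image $f(t)$ of $f_0$ under the limit satisfies $\|f(t)\|_{L^2}\leq\|f_0\|_{L^2}$, so its cumulative mass is continuous in $x$. For each $t$, the regularized fields therefore converge uniformly to the field of $f$, and $f$ is a weak solution.

\step{2}{Proof of (ii).}
Let $f_1$ satisfy \eqref{eq:Theta}, and let $f_2$ be any weak solution with the same datum. By H\"older's inequality, the right-hand side of \eqref{eq:force} is at most $\varpi(D(t))$, where
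\[
 \varpi(r):=Lr+C\inf_{p\geq1}\Theta(p)\,(4r)^{1-1/p}.
\]
This function is nondecreasing. Choosing $p=\log(1/r)$, we see that $\varpi(r)\leq Cr\,\Theta(\log(1/r))$ for small $r$. Therefore
\[
 \int_{0^+}\frac{\di r}{\sqrt{r\,\varpi(r)}}=\infty.
\]
The function $u(t):=\int_0^t(t-s)\,\varpi(D(s))\di s$ satisfies $D\leq u$, $\dot u\geq0$, $\ddot u\leq\varpi(u)$ and $u(0)=\dot u(0)=0$. Multiplying by $\dot u$ and integrating, we get $\dot u^2\leq2u\,\varpi(u)$. Osgood's lemma gives $u\equiv0$. The coupled trajectories thus coincide, and $f_1=f_2$.

\step{3}{Proof of (iii).}
In this case \eqref{eq:force} gives
\[
 \frac{D(t)}t\leq\int_0^ts\,\bigl(L+4\|\rho_{f_1}(s)\|_{L^\infty}\bigr)\frac{D(s)}s\di s.
\]
The function $D(t)/t$ is bounded and the coefficient is integrable. Gronwall's inequality gives $D\equiv0$.
\end{proof}

\end{document}
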